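# On overcomplete tensor decomposition with worst-case incoherent components

Claude

*Autonomous unpublished manuscript*

**Abstract.** A tensor of order $2k$ in dimension $d$ can be decomposed in polynomial time up to rank about $d^k$ if its components are generic, smoothed or random. We show that incoherence can replace these assumptions. Our first result is a deterministic algorithm that needs only bounds on the coherence and spectral norm of the factor matrices and on the least eigenvalue of one Gram matrix. When these are as for random factors, up to logarithms, it runs in polynomial time up to rank $d^{k-\gamma}$, for every fixed $\gamma>0$, and in quasi-polynomial time up to rank $d^k/\mathrm{polylog}(d)$. For sums of fourth powers, our second result removes the eigenvalue assumption and tolerates adversarial noise of polynomially small spectral norm. The main tool is an algorithm that lists all isolated rank-one tensors in an arbitrary subspace. We show that its running time is essentially optimal, and deduce that every real zero of condition number $\kappa$ of a homogeneous system of fixed degree can be found in time $\exp(\widetilde O(\kappa^2))$.

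## 1 Introduction

Writing a tensor as a short sum of rank-one terms is the computational core of the method of moments and of blind source separation. The problem is NP-hard in general [Hås90], and it is easy when the components are linearly independent [LRA93]. Much of the literature concerns the *overcomplete* case, in which the rank exceeds the dimension. We use the following formulation.

**Definition 1.1 (Tensor decomposition).** Fix $k\ge2$. The input is
$$T=\sum_{i=1}^n x_i\otimes c_i,\qquad x_i=a_i^{(1)}\otimes\cdots\otimes a_i^{(k)},$$
where the $a_i^{(l)}\in\mathbb R^d$ are unit vectors and $c_1,\dots,c_n\in\mathbb R^p$ are linearly independent. The goal is to find a decomposition of this form with $n$ terms. Let $A^{(l)}$ be the matrix with columns $a_i^{(l)}$, and put
$$\mu=\max_{l,\ i\ne j}|\langle a_i^{(l)},a_j^{(l)}\rangle|,\qquad \Lambda=\max_l\|A^{(l)}\|^2,\qquad \sigma=\lambda_{\min}\big([\langle x_i,x_j\rangle]_{i,j}\big).$$

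For $k=2$ these are third-order tensors with one long mode. Tensors of order $2k$ fit the definition by grouping their last $k$ modes into $c_i$. If $\sigma>0$, then no decomposition has fewer than $n$ terms. For $n\ge d$ we call
$$\mu=\widetilde O(d^{-1/2}),\qquad \Lambda=\widetilde O(n/d),\qquad \sigma=\widetilde\Omega(1)$$
the *standard parameters*. They describe independent random factors when $n\le d^k/\mathrm{polylog}(d)$.

**Decomposition without genericity.** For fourth-order tensors, the FOOBI algorithm [DL06, DCC07] reaches rank $\Omega(d^2)$. It requires a derived matrix with $\binom n2$ columns to have full rank. Conditions of this type have been verified for generic, smoothed and random components, also at higher orders [MSS16, HSS19, BCPV19, JLV23]. Under incoherence assumptions much less is known. Local iterations converge at high rank once they are started close to a component, but the known polynomial-time initialization needs $n=O(d)$ [AGJ15]. These two lines of work leave the following question open:

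> *Can every tensor with incoherent components be decomposed efficiently, up to nearly the rank that is tractable for random components?*

Our first result gives a positive answer at every even order.

**Theorem 1.2 (Worst-case decomposition).** *Consider Definition 1.1 with $\sigma>0$. There is a deterministic algorithm that, given $T$, $\xi\in(0,1/2)$, and $0<\delta\le1/(4k)$ with*
$$\mu^{2k-2}\Lambda\le\delta\sigma,\tag{1.1}$$
*runs in time $d^{O_k(1+\log d/\log(1/\delta))}\,\mathrm{poly}(p)\log(1/\xi)$ and returns unit rank-one tensors $y_1,\dots,y_n$ and vectors $\hat c_1,\dots,\hat c_n$ with*
$$\Big\|T-\sum_i y_i\otimes\hat c_i\Big\|\le\xi\|T\|.$$
*Suppose in addition that any $s$ or fewer columns of each $A^{(l)}$ form a matrix of squared spectral norm at most $K$, where*
$$kK\sqrt{2k\delta}+(K/s)^{k-1}\Lambda\le\sigma/2.\tag{1.2}$$
*Then, up to order and signs, $\|y_i-x_i\|\le\xi$ for all $i$, and $\sum_i\|\hat c_i-c_i\|^2\le\xi^2\sum_i\|c_i\|^2$.*

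With standard parameters, (1.1) holds with $\delta=\widetilde O(n/d^k)$. The dependence on $d$ is therefore $d^{O_k(1/\gamma)}$ for $n\le d^{k-\gamma}$, and $d^{O_k(\log d)}$ for $n\le d^k/\mathrm{polylog}(d)$. In both ranges, (1.2) follows from the upper half of the restricted isometry property with $K=O(1)$ and $s=\widetilde\Omega(d)$.

The exponent $k$ is best possible in this setting, since $\sigma>0$ forces $n\le d^k$. Beyond that rank there is evidence of hardness even for random components [Wei23]. Condition (1.1) alone does not make the decomposition unique (Proposition 8.2). In particular, it does not imply the condition of FOOBI.

**Table 1.** Selected algorithms for fourth-order tensors.

| Paper | Components | Rank | Running time |
|---|---|---|---|
| [LRA93] | linearly independent | $d$ | $\mathrm{poly}(d)$ |
| [DCC07, JLV23] | generic | $\Omega(d^2)$ | $\mathrm{poly}(d)$ |
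| [MSS16, HSS19, BCPV19] | smoothed or random | $\widetilde\Omega(d^2)$ | $\mathrm{poly}(d)$ |
| [AGJ15] | incoherent | $O(d)$ | $\mathrm{poly}(d)$ |
| This work | incoherent | $d^{2-\gamma}$ | $d^{O(1/\gamma)}$ |
| This work | incoherent | $\widetilde\Omega(d^2)$ | $d^{O(\log d)}$ |

**Adversarial noise.** Moment tensors are only known approximately. For sums of fourth powers we can tolerate arbitrary noise whose square flattening has polynomially small spectral norm. We then need no assumption on $\sigma$.

**Theorem 1.3 (Robust fourth-order decomposition).** *Fix $\gamma\in(0,1]$ and let $d$ be sufficiently large. Let $a_1,\dots,a_n\in\mathbb R^d$ be unit vectors, the columns of a matrix $A$ with coherence $\mu$ and $\Lambda=\|A\|^2$. Suppose that $\mu^2\Lambda\le d^{-\gamma}$, and that we are given the symmetric matrix*
$$M=\sum_{i=1}^n(a_i\otimes a_i)(a_i\otimes a_i)^\top+E,\qquad\|E\|\le d^{-\gamma}.$$
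*In deterministic time $d^{O(1/\gamma)}$ one can compute a list that contains each $a_i$ up to sign and error $O_\gamma(d^{-\gamma/4})$. If any $\lceil8\Lambda\rceil$ or fewer columns of $A$ have squared spectral norm at most $2$, then one can return exactly $n$ vectors, one for each $a_i$, with error $O(d^{-\gamma})$.*

**Isolated rank-one tensors.** Theorem 1.2 reduces to finding rank-one tensors in $W=\mathrm{span}(x_1,\dots,x_n)$. We show that a first-order condition at the tensor being sought is enough. Nothing is assumed about the rest of $W$.

**Definition 1.4 (Isolation).** The *tangent space* at a unit tensor $x=x^{(1)}\otimes\cdots\otimes x^{(k)}$ is spanned by the tensors obtained by replacing one factor $x^{(l)}$ by a vector orthogonal to it. If $x$ lies in a subspace $W$, we call it *$\rho$-isolated* when every tangent vector $w$ satisfies
$$\|P_Ww\|^2\le\rho\cdot\mathrm{dist}(w,W)^2 .$$

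**Theorem 1.5 (Listing isolated rank-one tensors).** *Let*
$$\ell=\begin{cases}1+\log d/\log(1/\rho)&\text{if }0<\rho\le1/2,\\ \rho\log(2\rho d)&\text{if }\rho>1/2.\end{cases}$$
*Given a subspace $W\subseteq(\mathbb R^d)^{\otimes k}$, $\rho$, and $\xi\in(0,1/2)$, a deterministic algorithm returns in time $d^{O_k(\ell)}\log(1/\xi)$ a list of $d^{O_k(\ell)}$ unit rank-one tensors. The list contains every $\rho$-isolated $x\in W$ up to sign and error $\xi$.*

For $k=2$, the exponent is optimal up to a constant for small $\rho$, and up to logarithmic factors for $1\le\rho\le d$, because there can be that many solutions (Proposition 8.1). Section 9 gives a consequence for polynomial systems.

## 2 Related Work

**Overcomplete decomposition.** Sum-of-squares algorithms handle worst-case components when the order of the tensor is large enough in terms of $\Lambda$ and the separation of the components [BKS15, MSS16]. They are not known to reach rank near $d^k$ at order $2k$. The subspace power method [KP19] is a local search for rank-one tensors in $W$. Its landscape has been analyzed under deterministic conditions, on a superlevel set in the overcomplete case [KKP21]. We use a variant of its iteration as our last step. For random components, tradeoffs between rank and time beyond the spectral threshold appear in [TD26].

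**Rank-one tensors in a subspace.** Deciding whether a space of matrices contains one of rank one is NP-hard [BFS99]. The constant-gap version can be solved in time $\exp(\widetilde O(\sqrt d))$ [BKS17, AHR26]. The lifted spaces that we use come from the linear-algebraic hierarchies of [DD17, JLV22, JLV23]. Those works need the lifted space to contain nothing beyond the lifts of true solutions. Our analysis allows it to be much larger.

**Techniques.** Reading off solutions of equations as joint eigenvalues is classical [AS88]. We search for approximate joint eigenvalues with a pruned tree in the style of [GL89, KM93]. A related idea in quantum information is to learn a verifiable state from measurements that barely disturb it [FGH+10]. Our treatment of noise combines the Davis–Kahan argument [DK70] with an exponential decay estimate of Combes–Thomas type [CT73]. The first example in Section 8 uses the symmetries of tensor powers of stabilizer states; see [GNW21].

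## 3 Technical Overview

### 3.1 Amplifying isolation

Take $t$ copies of each of the $k$ modes. Let $W^{(t)}$ consist of the tensors whose slices lie in $W$ for every way of choosing one copy of each mode. It contains $x^{\otimes t}$ for every rank-one $x\in W$.

Fix an isolated $x$. Split each position into the direction of the corresponding factor of $x$ and its orthogonal complement, and call a position in the complement *bad*. Isolation says that a vector in $W$ has at most $\rho$ times as much weight on one bad position as on two or more. For a vector in $W^{(t)}$ we can apply this repeatedly, always grouping a bad position with good ones. Weight on a single bad position then forces exponentially more weight on many bad positions. So the weight on a single bad position is exponentially small in $t$ (Lemma 5.2).

### 3.2 Extracting the solutions

Let $\Pi$ project onto $W^{(t)}$, and let a symmetric matrix $G$ act on one position of mode $l$. Then $Gx^{\otimes t}$ is $\langle x^{(l)},Gx^{(l)}\rangle x^{\otimes t}$ plus a vector with one bad position, which $\Pi$ nearly annihilates. Thus $x^{\otimes t}$ is an approximate eigenvector of every $\Pi G\Pi$, and its eigenvalues determine $x$.

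These matrices need not commute. The error is also far larger than the typical gap between their eigenvalues, so diagonalizing a random combination is not enough. Instead we apply spectral projectors of the matrices one after another. The squared Frobenius norms of all products of a given length sum to the dimension, while the product that follows $x^{\otimes t}$ keeps constant norm. Discarding the small products leaves a short list (Lemma 5.3).

### 3.3 Handling noise

With noise, $a\otimes a$ is only close to the subspace that we can compute, and the lifted space may be zero. We replace it by the low eigenspace of the sum of the constraint violations. Configurations with both good and bad positions have large violation, so this eigenspace has exponentially small weight on configurations with about $t/2$ bad positions. This separates a small perturbation of $a^{\otimes t}$ from the rest of the eigenspace, and the perturbed vector is again an approximate joint eigenvector (Lemma 7.1).

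## 4 Preliminaries

### 4.1 Organization

Section 5 proves Theorem 1.5, Section 6 proves Theorem 1.2, and Section 7 proves Theorem 1.3. Section 8 contains the examples showing tightness and non-uniqueness. Section 9 treats polynomial systems.

### 4.2 Notation

We write $\|\cdot\|$ for the Euclidean norm of vectors and tensors and for the spectral norm of operators, and $\|\cdot\|_F$ for the Frobenius norm. The orthogonal projector onto $W$ is $P_W$. We assume $d\ge2$, and $\widetilde O,\widetilde\Omega$ hide polylogarithmic factors. Running times count arithmetic operations on real numbers, with the eigendecomposition of a symmetric $D\times D$ matrix costing $\mathrm{poly}(D)$.

For a unit rank-one tensor $x$, let $Q_0$ project onto $x$, let $Q_1$ project onto the tangent space, and let $Q_2=I-Q_0-Q_1$. We put $G_{ij}=(e_ie_j^\top+e_je_i^\top)/2$.

To *round* a matrix $Z$ means to take a top unit eigenvector $u$ of $(Z+Z^\top)/2$. This vector minimizes $\|Z-uu^\top\|_F$ over unit vectors. Hence, for every unit $a$,
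$$\min_\pm\|u\pm a\|\le\|uu^\top-aa^\top\|_F\le2\|Z-aa^\top\|_F.\tag{4.1}$$

## 5 Listing Isolated Rank-One Tensors

### 5.1 Basic facts

If $x\in W$ is $\rho$-isolated, then $\|Q_1P_W\|^2\le\rho/(1+\rho)$. Applying this to $w-Q_0w\in W$ gives
$$\|Q_1w\|^2\le\rho\,\|Q_2w\|^2\qquad\text{for all }w\in W.\tag{5.1}$$

Let $y$ be a unit rank-one tensor with $\langle x,y\rangle\ne0$. Its factors are proportional to $x^{(l)}+\phi_l$ with $\phi_l\perp x^{(l)}$. We define $\Delta_x(y)^2=\sum_l\|\phi_l\|^2$.

**Fact 5.1.** *Write $\Delta=\Delta_x(y)$ and $\alpha=|\langle x,y\rangle|$. Then $\alpha\ge e^{-\Delta^2/2}$, $\min_\pm\|y\pm x\|\le\Delta$, and $\|Q_1y\|=\alpha\Delta$. If $\Delta\le1$, then $\|Q_2y\|\le\alpha\Delta^2$.*

*Proof.* Expand $y=\pm\alpha\bigotimes_l(x^{(l)}+\phi_l)$ into orthogonal terms. We have $\alpha^{-2}=\prod_l(1+\|\phi_l\|^2)\le e^{\Delta^2}$, so $2-2\alpha\le\Delta^2$. The last claim uses $e^u-1-u\le u^2$ for $u\in[0,1]$. ∎

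### 5.2 Proof of Theorem 1.5

Consider $(\mathbb R^d)^{\otimes kt}$, with positions $(l,i)\in[k]\times[t]$. A *transversal* is a set of positions $e=\{(1,i_1),\dots,(k,i_k)\}$. Let $W_e$ be the space $W$ on the positions of $e$, tensored with the full space on all other positions. Define
$$W^{(t)}=\bigcap_eW_e .$$

Given $x$ and a set $S$ of positions, let $P_S$ be the projector that acts at $(l,i)$ as $I-x^{(l)}x^{(l)\top}$ if $(l,i)\in S$, and as $x^{(l)}x^{(l)\top}$ otherwise. These projectors are mutually orthogonal and sum to $I$.

We prove the theorem from three lemmas, whose proofs follow. The first is the main one.

**Lemma 5.2 (Amplification).** *Let $x\in W$ be $\rho$-isolated. Put $\rho_0=\min\{\rho,1/2\}$ and $\theta=\rho/\rho_0$. For an integer $r\ge1$, let $t=\lceil4\theta kr\rceil$. Then every unit $u\in W^{(t)}$ satisfies*
$$\sum_{|S|=1}\|P_Su\|^2\le2t\theta\rho_0^{\,r}.$$

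Call $b\in\mathbb R^m$ a *$\tau$-joint eigenvalue* of $B_1,\dots,B_m$ if some unit vector $\psi$ has $\|B_j\psi-b_j\psi\|\le\tau$ for all $j$.

**Lemma 5.3 (Extraction).** *Given symmetric $D\times D$ matrices $B_1,\dots,B_m$ and $\varepsilon>0$, one can compute at most $4(m+1)D$ vectors in time $\mathrm{poly}(m,D)$ with the following property. Every $\tau$-joint eigenvalue with $\tau\le\varepsilon/(4m(m+1))$ is within $\ell_\infty$ distance $\varepsilon$ of one of them.*

A *refinement step* simultaneously replaces each factor $y^{(l)}$ of $y$ by the normalized contraction of $P_Wy$ with the other $k-1$ factors of $y$. A candidate is discarded if a contraction vanishes.

**Lemma 5.4 (Refinement).** *Let $x\in W$ be $\rho$-isolated and put $g=1/(2+2\rho)$. If $\Delta_x(y)\le g/(20\sqrt k)$, then a refinement step produces $y'$ with $\Delta_x(y')\le(1-g/2)\Delta_x(y)$.*

*Proof of Theorem 1.5.* Put
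$$m=kd^2,\qquad\varepsilon=\frac1{80kd(1+\rho)},\qquad r=\left\lceil\frac{C\log(kd(1+\rho))}{\log(1/\rho_0)}\right\rceil,$$
where $C$ is a large absolute constant. Take $t$ as in Lemma 5.2, so that $t=O_k(\ell)$. Let $\tau^2=2t\theta\rho_0^r$. Since $t\le5\theta kr$ and $r\rho_0^{r/2}\le2$, we have $\tau^2\le20k\theta^2\rho_0^{r/2}$. For large $C$ this gives $\tau\le\varepsilon/(4m(m+1))$.

The algorithm has four steps.

1. Compute the projector $\Pi$ onto $W^{(t)}$.
2. Form the $m$ matrices $B_{l,i,j}=\Pi G_{ij}\Pi$, where $G_{ij}$ acts at position $(l,1)$.
3. Run Lemma 5.3. View each output as $k$ matrices of size $d\times d$, and round them to obtain the factors of a candidate $y$.
4. Apply $O((1+\rho)\log(1/\xi))$ refinement steps to each candidate.

The ambient dimension is $D=d^{kt}$ and $t\ge\rho$, so the time and list size are as claimed.

Let $x$ be $\rho$-isolated and put $\psi=x^{\otimes t}\in W^{(t)}$. With $G_{ij}$ acting at $(l,1)$,
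$$G_{ij}\psi=x_i^{(l)}x_j^{(l)}\psi+w,$$
where $\|w\|\le1$ and $w$ lies in the range of $P_{\{(l,1)\}}$. Lemma 5.2 gives $\|\Pi w\|\le\tau$. So the numbers $x_i^{(l)}x_j^{(l)}$ form a $\tau$-joint eigenvalue, and one output of Lemma 5.3 approximates every $x^{(l)}x^{(l)\top}$ within $d\varepsilon$ in Frobenius norm.

By (4.1), the angle between the lines of $y^{(l)}$ and $x^{(l)}$ has sine at most $\sqrt2\,d\varepsilon$, and hence tangent at most $2d\varepsilon$. Therefore
$$\Delta_x(y)\le2\sqrt k\,d\varepsilon=\frac g{20\sqrt k}.$$
Lemma 5.4 and Fact 5.1 finish the proof. ∎

### 5.3 Proof of Lemma 5.2

Let $S$ be a random set of positions, taking each value $S$ with probability $\|P_Su\|^2$. Fix a transversal $e$ and a set $S_0$ of positions outside $e$. Apply to $u$ the factors of $P_{S_0}$ at the positions outside $e$. The result still lies in $W_e$. Expanding it in an orthonormal basis on the outside positions, and applying (5.1) to each slice, we get
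$$\Pr[S\setminus e=S_0,\ |S\cap e|=1]\le\rho\,\Pr[S\setminus e=S_0,\ |S\cap e|\ge2].$$

Put $z=\rho_0^{1/(k-1)}<1$. Multiply by $z^{|S_0|+1}$ and sum over $S_0$. On the right, $|S|\le|S_0|+k$, so $\rho z^{|S_0|+1}\le\rho z^{1-k}z^{|S|}=\theta z^{|S|}$. Averaging over a uniformly random transversal now yields
$$\mathbb E\big[z^{|S|}f(S)\big]\le0,\qquad f(S):=\Pr_e[|S\cap e|=1]-\theta\Pr_e[|S\cap e|\ge2].\tag{5.2}$$

For fixed $S$, the variable $Y=|S\cap e|$ is a sum of $k$ independent indicators. Its mean is $\beta=|S|/t$, and $\mathbb E[Y(Y-1)]\le\beta^2$. We have
$$\mathbb 1[Y=1]\ge Y-Y(Y-1),\qquad\mathbb 1[Y\ge2]\le Y(Y-1).$$
Since $\theta\ge1$, it follows that $f(S)\ge\beta-2\theta\beta^2$.

If $|S|\le kr$, then $\beta\le1/(4\theta)$, and so $f(S)\ge|S|/(2t)\ge0$. If $|S|>kr$, then $z^{|S|}f(S)\ge-\theta z^{kr+1}$. Substituting into (5.2),
$$\frac z{2t}\Pr[|S|=1]\le\theta z^{kr+1}.$$
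The lemma follows because $z^{kr}\le\rho_0^r$. ∎

### 5.4 Proof of Lemma 5.3

For each $s\in\{0,\dots,m\}$, partition $\mathbb R$ into half-open cells with endpoints in $\varepsilon(\mathbb Z+s/(m+1))$. Let $E_j(J)$ be the spectral projector of $B_j$ for the cell $J$. For each $j$, at most $D$ of these are nonzero. Give a sequence of cells the weight
$$\omega(J_1,\dots,J_j)=\|E_j(J_j)\cdots E_1(J_1)\|_F^2 .$$
The weights of the one-step extensions of a sequence sum to its own weight, and the empty sequence has weight $D$. So at each length at most $4D$ sequences have weight at least $1/4$, and we can find them all by extending the survivors of the previous length. We output the left endpoints of the surviving sequences of length $m$, for every $s$.

Let $b$ be a $\tau$-joint eigenvalue with vector $\psi$. Each $b_j$ is at distance less than $\varepsilon/(2m+2)$ from an endpoint for at most one value of $s$. Choose $s$ for which this happens for no $j$, and let $J_j$ be the cell containing $b_j$. Then
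$$\|(I-E_j(J_j))\psi\|\le\frac{(2m+2)\tau}\varepsilon\le\frac1{2m}.$$
By telescoping, $\|E_j(J_j)\cdots E_1(J_1)\psi-\psi\|\le1/2$ for every $j$. So every prefix of $(J_1,\dots,J_m)$ has weight at least $1/4$. ∎

### 5.5 Proof of Lemma 5.4

Rescaling the factors changes the step only by signs, so take $y=\bigotimes_l(x^{(l)}+\phi_l)$. Write $\Delta=\Delta_x(y)$. Since $\|P_WQ_1\|\le\sqrt{\rho/(1+\rho)}\le1-g$, Fact 5.1 gives
$$P_Wy=x+w,\qquad w\perp x,\qquad\|w\|\le(1-g)\Delta+\Delta^2\le2\Delta.$$

Let $w_l$ be the contraction of $w$ with all factors of $x$ except the $l$-th. Then $w_l\perp x^{(l)}$ and $\sum_l\|w_l\|^2\le\|w\|^2$. The product of the other factors of $y$ differs from that of $x$ by at most $(e^{\Delta^2}-1)^{1/2}\le2\Delta$. So, before normalization, the new $l$-th factor is within $4\Delta^2$ of $x^{(l)}+w_l$. It follows that
$$\Delta_x(y')\le\frac{\|w\|+4\sqrt k\,\Delta^2}{1-4\Delta^2}\le\frac{1-g+5\sqrt k\,\Delta}{1-4\Delta^2}\,\Delta\le\frac{1-3g/4}{1-g/100}\,\Delta\le(1-g/2)\Delta.\qquad∎$$

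## 6 Decomposition with Incoherent Components

Let $X$ and $C$ be the matrices with columns $x_i$ and $c_i$. As a $d^k\times p$ matrix, $T=XC^\top$. Since $C$ has full column rank, the column space of $T$ is $W=\mathrm{span}(x_1,\dots,x_n)$. By the definition of $\sigma$,
$$\sigma\|P_Ww\|^2\le\sum_j\langle x_j,w\rangle^2\qquad\text{for every }w.\tag{6.1}$$

**Lemma 6.1.** *Under (1.1), every $x_i$ is $\rho$-isolated in $W$, with $\rho=2k\delta\le1/2$.*

*Proof.* Let $w$ be a tangent vector at $x_i$, with $\phi_l$ in mode $l$, so that $\|w\|^2=\sum_l\|\phi_l\|^2$. Then $\langle x_i,w\rangle=0$. For $j\ne i$,
$$\langle x_j,w\rangle^2\le k\mu^{2k-2}\sum_l\langle a_j^{(l)},\phi_l\rangle^2 .$$
Summing over $j$ and using (6.1) gives $\|P_Ww\|^2\le k\delta\|w\|^2$. Finally, $k\delta\le\rho/(1+\rho)$. ∎

**Proof of Theorem 1.2.** We first note that $\sigma\ge1/(4n^2)$. If $\mu^k\le1/(2n)$, this follows from Gershgorin's theorem. Otherwise (1.1) gives $\sigma\ge\mu^{2k}\ge1/(4n^2)$.

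**Finding a decomposition.** Run Theorem 1.5 on $W$ with $\rho=2k\delta$ and accuracy
$$\xi'=\xi\,(4kn^2)^{-n-2}.$$
Since $n=\dim W\le d^k$, the time is as claimed. Discard every candidate $y$ with $\mathrm{dist}(y,W)>\xi'$. By Lemma 6.1, each $x_i$ is still represented up to sign and error $\xi'$.

Choose $y_1,\dots,y_n$ greedily, each time maximizing the distance of $P_Wy$ from the span of the projections already chosen. Before each choice there is a unit $w\in W$ orthogonal to that span. By (6.1), some $i$ has $|\langle w,x_i\rangle|\ge\sqrt{\sigma/n}$. So the maximal distance is at least $\sqrt{\sigma/n}-\xi'\ge1/(4n^{3/2})$.

Let $Y$ have columns $y_i$, and put $\widetilde Y=P_WY$. The singular values of $\widetilde Y$ are at most $\sqrt n$, and their product is at least $(4n^{3/2})^{-n}$. The smallest is therefore at least $(4n^2)^{-n}$. Solve $T=\widetilde Y\widehat C^\top$ for $\widehat C$. Then
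$$\|T-Y\widehat C^\top\|_F\le\sqrt n\,\xi'\,(4n^2)^n\|T\|_F\le\xi\|T\|_F .$$

**Identifying the components.** Now assume (1.2). We may take $K\le n$. Fix a surviving candidate $y$ and an index $i$. With $Q_1,Q_2$ defined at $x_i$, inequality (5.1) for $P_Wy$ gives
$$\|Q_1y\|\le\sqrt\rho\,\|Q_2y\|+2\xi'.$$
Suppose $\langle x_i,y\rangle\ne0$ and apply Fact 5.1. If $\Delta_{x_i}(y)\le1$, then $e^{-1/2}(1-\sqrt\rho)\Delta_{x_i}(y)\le2\xi'$. If $\Delta_{x_i}(y)>1$, then $|\langle x_i,y\rangle|\le\|Q_1y\|$. Thus in all cases
$$\min_\pm\|y\pm x_i\|\le12\xi'\qquad\text{or}\qquad|\langle x_i,y\rangle|\le\sqrt\rho+2\xi'.$$

Suppose the second alternative holds for every $i$. Put $\alpha_{il}=\langle a_i^{(l)},y^{(l)}\rangle$. Let $J$ be the union, over $l$, of the $\min\{s,n\}$ indices with the largest $|\alpha_{il}|$. Outside $J$ we have $\alpha_{il}^2\le K/s$ for all $l$. Also $\sum_{i\in J}|\langle x_i,y\rangle|\le\sum_{i\in J}|\alpha_{i1}\alpha_{i2}|\le kK$. Hence
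$$\sum_i\langle x_i,y\rangle^2\le kK(\sqrt\rho+2\xi')+(K/s)^{k-1}\Lambda\le\frac\sigma2+2kn\xi'\le\frac{3\sigma}4 .$$
This contradicts (6.1), because $\|P_Wy\|^2>3/4$.

So every chosen candidate is within $12\xi'\le\xi$ of some $\pm x_i$. The indices are distinct, since $24\xi'<1/(4n^{3/2})$. After reordering and fixing signs, $\widetilde Y(\widehat C-C)^\top=(X-\widetilde Y)C^\top$. Therefore
$$\|\widehat C-C\|_F\le12\sqrt n\,\xi'(4n^2)^n\|C\|_F\le\xi\|C\|_F.\qquad∎$$

## 7 Robustness to Adversarial Noise

The following lemma takes the place of Lemma 5.2. We first derive Theorem 1.3 from it.

**Lemma 7.1.** *Let $F$ be an orthogonal projector on $\mathbb R^d\otimes\mathbb R^d$, and let $a$ be a unit vector. Suppose that*
$$\|(I-F)(a\otimes a)\|,\quad\|F(a\otimes\phi)\|,\quad\|F(\phi\otimes a)\|\ \le\ \eta\qquad\text{for all unit }\phi\perp a.$$
*For an integer $r\ge1$, put $t=4r+4$, and assume $\nu:=3t^2\eta\le1/8$. On $(\mathbb R^d)^{\otimes t}$, let $H=\sum_{i<j}(I-F)_{ij}$, where the subscript indicates the positions acted on. Let $\Pi$ be the spectral projector of $H$ for $[0,1/2]$.*

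*Then there is a unit vector $\Psi$ with $1-\langle\Psi,a^{\otimes t}\rangle^2\le\nu^2$ such that every symmetric $G$ acting on the first position, with $\|G\|\le1$, satisfies*
$$\|\Pi G\Pi\Psi-\langle\Psi,G\Psi\rangle\Psi\|\le13\nu^r .$$

### 7.1 Proof of Theorem 1.3

Put $\delta=d^{-\gamma}$ and $M_0=M-E$. Let $F$ project onto the eigenvectors of $M$ with eigenvalue above $\sqrt\delta$, and fix $a=a_i$. Since $(a\otimes a)(a\otimes a)^\top\preceq M+\delta I$, we have
$$\|(I-F)(a\otimes a)\|^2\le\sqrt\delta+\delta.$$
Moreover, $\sqrt\delta\,F\preceq M+\delta I\preceq M_0+2\delta I$. So for unit $\phi\perp a$,
$$\sqrt\delta\,\|F(a\otimes\phi)\|^2\le\sum_{j\ne i}\langle a_j,a\rangle^2\langle a_j,\phi\rangle^2+2\delta\le\mu^2\Lambda+2\delta\le3\delta,$$
and the same holds for $\phi\otimes a$. Thus Lemma 7.1 applies with $\eta=\sqrt3\,\delta^{1/4}$. Take $r=\lceil64/\gamma\rceil$. For large $d$ we have $1/d\le\nu\le d^{-\gamma/8}\le1/8$, so $\nu^r\le d^{-8}$.

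**The list.** Run Lemma 5.3 on the $d^2$ matrices $\Pi G_{jj'}\Pi$ with $\varepsilon=d^{-2}$, and round each output. This takes time $d^{O(1/\gamma)}$.

The joint eigenvalue supplied by Lemma 7.1 is the partial trace of $\Psi\Psi^\top$ over all positions but the first. The partial trace does not increase the trace norm, so this matrix is within $2\nu$ of $aa^\top$ in Frobenius norm. By (4.1), some list element is within $4\nu+2/d\le6\nu$ of $\pm a$. This proves the first claim.

**Pruning.** Under the additional hypothesis, separating the $\lceil8\Lambda\rceil$ largest terms shows that every unit $u$ satisfies
$$\sum_j\langle a_j,u\rangle^4\le2\max_j\langle a_j,u\rangle^2+\tfrac14\le3.\tag{7.1}$$
Keep the list elements $u$ with
$$\|(I-F)(u\otimes u)\|\le13\nu\qquad\text{and}\qquad\langle u\otimes u,M(u\otimes u)\rangle\ge\tfrac12 .$$
Every $u$ within $6\nu$ of some $\pm a_i$ is kept.

Conversely, let $u$ be kept and put $\alpha_i=\langle a_i,u\rangle$. With $Q_1$ defined at $a_i\otimes a_i$,
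$$\sqrt{2\alpha_i^2(1-\alpha_i^2)}=\|Q_1(u\otimes u)\|\le\|Q_1F\|+13\nu\le\sqrt2\,\eta+13\nu\le14\nu .$$
So each $\alpha_i^2$ is within $(14\nu)^2$ of $0$ or of $1$. By (7.1) and the second test, they cannot all be close to $0$. Since $\mu\le\sqrt\delta$, a maximal set of kept vectors with pairwise inner products at most $1/2$ in absolute value has exactly one vector near each $\pm a_i$.

**Improving the error.** Rescale such a vector to $u=a_i+\phi$, with $\phi\perp a_i$ and $\|\phi\|=O(\nu)$. Let $u'$ be the contraction of $M(u\otimes u)$ with $u$. For every unit $w$, Hölder's inequality and (7.1) give
$$|\langle u'-a_i,w\rangle|\le\sum_{j\ne i}4\big(|\langle a_j,a_i\rangle|^3+|\langle a_j,\phi\rangle|^3\big)|\langle a_j,w\rangle|+3\delta\le7\delta+12\|\phi\|^3 .$$
Two such steps reduce the error from $O_\gamma(\delta^{1/4})$ to $O(\delta)$. ∎

### 7.2 Proof of Lemma 7.1

Call a position *bad* if it lies in $a^\perp$. Let $P_j$ project onto the tensors with exactly $j$ bad positions. Put $\zeta=\nu^r$ and $h=t/2$.

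**A comparison operator.** Define $Q_0,Q_1,Q_2$ at $a\otimes a$, and put $F'=Q_0+Q_2FQ_2$. Then
$$F-F'=(F-I)Q_0+FQ_1+Q_0FQ_2+Q_1FQ_2,$$
so $\|F-F'\|\le(2+2\sqrt2)\eta\le5\eta$. Write $H=H'+V$ with $H'=\sum_{i<j}(I-F')_{ij}$. Then $\|V\|\le\nu$, and $V$ changes the number of bad positions by at most $2$.

The operator $H'$ commutes with every $P_j$ and annihilates $a^{\otimes t}$. Since $I-F'\succeq Q_1$, it is at least $j(t-j)$ on the range of $P_j$. This is at least $7$ for $1\le j\le t-1$.

**Decay towards the middle.** Put $X_j=P_j\Pi$. As $H$ commutes with $\Pi$,
$$H'X_j=X_jH\Pi-P_jV\Pi .$$
For $1\le j\le t-1$ this gives $7\|X_j\|\le\frac12\|X_j\|+\nu\sum_{|j'-j|\le2}\|X_{j'}\|$. Hence $\|X_j\|\le\nu\max_{|j'-j|\le2}\|X_{j'}\|$. Iterating $r$ times, we get $\|X_j\|\le\zeta$ for $2r-1\le j\le t-2r+1$. In particular,
$$\|X_j\|\le\zeta\qquad\text{for }h-1\le j\le h+2.\tag{7.2}$$

**The vector $\Psi$.** Let $R=\sum_{j\le h}P_j$, and consider $H_R=RHR$ on the range of $R$. By Weyl's inequality, it has one eigenvalue $\lambda\in[0,\nu]$, and all its other eigenvalues are at least $6$. Let $\Psi$ be a unit eigenvector for $\lambda$. Then $\|H'\Psi\|\le2\nu$, so $\|(I-P_0)\Psi\|\le\nu$, as required.

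Put $R'=R-\Psi\Psi^\top$ and $Y=R'\Pi$. Computing $R'H\Pi$ in two ways gives
$$H_RY=YH\Pi-R'V(X_{h+1}+X_{h+2}).$$
Thus $6\|Y\|\le\frac12\|Y\|+2\nu\zeta$, and so
$$\|\Pi R'\|=\|Y\|\le\zeta.\tag{7.3}$$

Since $H\succeq0$ and $\langle\Psi,H\Psi\rangle=\lambda\le1/8$, we have $\|\Pi\Psi\|\ge1/2$. For $j\in\{h-1,h\}$,
$$X_j=P_jY+(P_j\Psi)(\Pi\Psi)^\top,$$
so (7.2) and (7.3) give $\|P_j\Psi\|\le4\zeta$. It follows that
$$\|H\Psi-\lambda\Psi\|=\|(I-R)V(P_{h-1}+P_h)\Psi\|\le8\nu\zeta\le\zeta .$$
The eigenvalues of $H$ outside $[0,1/2]$ exceed $\lambda$ by more than $1/4$. Therefore $\|(I-\Pi)\Psi\|\le4\zeta$.

**Putting it together.** With $b=\langle\Psi,G\Psi\rangle$,
$$G\Psi-b\Psi=R'G\Psi+(I-R)GP_h\Psi .$$
Hence $\|\Pi(G\Psi-b\Psi)\|\le\zeta+4\zeta$. Finally,
$$\|\Pi G\Pi\Psi-b\Psi\|\le\|\Pi(G\Psi-b\Psi)\|+2\|(I-\Pi)\Psi\|\le13\zeta.\qquad∎$$

## 8 Limits of the Results

The list in Theorem 1.5 cannot be much shorter. We count solutions up to sign. Padding with zero coordinates preserves isolation, so both examples extend to larger dimensions.

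**Proposition 8.1.**

1. *For every prime $q\ge11$, even $m\ge2$, and $d=q^m$, some subspace of $\mathbb R^d\otimes\mathbb R^d$ contains at least $d^{\log d/(4\log q)}$ rank-one tensors that are $4/(q-3)$-isolated.*
2. *For every $d\ge2$, some subspace of $\mathbb R^d\otimes\mathbb R^d$ contains $2^{d-1}$ rank-one tensors that are $d/2$-isolated.*

*Proof.* (1) Index the coordinates by $\mathbb F_q^m$. Let $W$ be the space of functions on pairs $(y,z)$ that are invariant under $(y,z)\mapsto(g_{11}y+g_{12}z,\,g_{21}y+g_{22}z)$ for all $g\in\mathrm{GL}_2(\mathbb F_q)$. If $\psi$ is the normalized indicator of a subspace $U\subseteq\mathbb F_q^m$, then $\psi\otimes\psi\in W$. There are at least $q^{m^2/4}$ such subspaces. For unit $\phi\perp\psi$,
$$\|P_W(\phi\otimes\psi)\|^2=\mathbb E_g\sum_{y,z}\phi(y)\,\psi(z)\,\phi(g_{11}y+g_{12}z)\,\psi(g_{21}y+g_{22}z).$$
If $g_{12}g_{21}\ne0$, then only $y,z\in U$ contribute, and the sum equals $|U|^{-1}(\sum_{y\in U}\phi(y))^2=0$. The remaining $g$ have probability at most $2/(q+1)$, and each contributes at most $1$. The same bound holds for $\psi\otimes\phi$. So $\|P_WQ_1\|^2\le4/(q+1)$, which is the claim.

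(2) Let $W$ be the space of symmetric matrices with constant diagonal. It contains $xx^\top$ for every $x\in\{\pm d^{-1/2}\}^d$. Take $w=\phi x^\top+x\phi'^\top$ with $\phi,\phi'\perp x$. Its diagonal sums to zero, so its antisymmetric part and its diagonal are both orthogonal to $W$. Hence
$$\mathrm{dist}(w,W)^2\ge\tfrac12\|\phi-\phi'\|^2+\tfrac1d\|\phi+\phi'\|^2\ge\tfrac2d\|w\|^2.\qquad∎$$

Next we show that some condition beyond (1.1) is needed to identify the components.

**Proposition 8.2.** *For $k=2$ and $d$ a large power of $4$, there are factors with $\mu^2\Lambda/\sigma=O(d^{-1/2})$ for which $T$ has several decompositions with $n$ terms.*

*Proof.* Let $J_d$ be the all-ones matrix. Let $U$ be the $d\times d$ tensor power of $\frac12J_4-I_4$. It is orthogonal, has entries $\pm d^{-1/2}$, and fixes $v=\mathbf 1/\sqrt d$. For $i\in[d]$, put
$$f_i=\frac{e_i-\mathbf 1/d}{\sqrt{1-1/d}},\qquad f_{d+i}=Uf_i,\qquad f_i'=f_i,\qquad f'_{d+i}=-f_{d+i}.$$
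These unit vectors are orthogonal to $v$. The sums of $f_i$, of $f_i'$, and of $f_i\otimes f_i'$ over $i\in[2d]$ all vanish. With $n=2d$, $\alpha^2=d^{-1/2}$ and $\beta^2=1-\alpha^2$, define
$$a_i^{(1)}=\alpha v+\beta f_i,\qquad a_i^{(2)}=\alpha v+\beta f_i'.$$
Then $\mu=O(d^{-1/2})$ and $\Lambda=O(\sqrt d)$.

Since $\langle f_i,f_{d+j}\rangle=(U_{ij}-1/d)/(1-1/d)$, the Gram matrix $\Gamma$ of the $f_i\otimes f_i'$ is within $O(1/d)$ in spectral norm of
$$\begin{pmatrix}I&-J_d/d\\-J_d/d&I\end{pmatrix}.$$
The Gram matrix of the $x_i$ dominates $J_{2d}/d+\beta^4\Gamma$, so $\sigma\ge1-O(d^{-1/2})$.

Finally, $\sum_ix_i=2\sqrt d\,v\otimes v$. So $v\otimes v$ can replace any one $x_i$ in a basis of $W$, and each such basis gives another decomposition. ∎

## 9 Consequences for Polynomial Systems

Consider a system of real forms $f_j(z)=\langle F_j,z^{\otimes k}\rangle$, with each $F_j$ a symmetric tensor. After Gram–Schmidt, we may assume that the $F_j$ are orthonormal. We say that a unit zero $z$ has *condition number at most $\kappa$*, where $\kappa\ge1$, if
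$$\sum_j\langle\nabla f_j(z),\phi\rangle^2\ge\frac k{\kappa^2}\|\phi\|^2\qquad\text{for all }\phi\perp z.$$
Such a bound is normally used to control local iterations near $z$. It also controls the cost of finding $z$ with no starting point.

**Corollary 9.1.** *A system of real forms of degree $k$ in $d$ variables has at most $d^{O_k(\kappa^2\log(\kappa d))}$ real unit zeros of condition number at most $\kappa$. A list containing all of them, up to sign and error $\xi$, can be computed in time $d^{O_k(\kappa^2\log(\kappa d))}\log(1/\xi)$.*

*Proof.* Let $W$ be the space of symmetric tensors orthogonal to all the $F_j$. Let $w$ be a tangent vector at $z^{\otimes k}\in W$, with $\phi_l$ in mode $l$. Its symmetrization $\bar w$ has $\bar\phi=\frac1k\sum_l\phi_l$ in every mode. Thus $\|\bar w\|^2=k\|\bar\phi\|^2$ and $\langle F_j,\bar w\rangle=\langle\nabla f_j(z),\bar\phi\rangle$. Therefore
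$$\mathrm{dist}(w,W)^2=\|w-\bar w\|^2+\sum_j\langle F_j,\bar w\rangle^2\ge\|w\|^2/\kappa^2,$$
and $z^{\otimes k}$ is $\kappa^2$-isolated. Apply Theorem 1.5 and output the first factor of each tensor in the list. The bound on the list size does not depend on $\xi$, so letting $\xi\to0$ bounds the number of zeros. ∎

## 10 Conclusion

We showed that even-order tensors with incoherent components can be decomposed in polynomial time up to a factor $d^\gamma$ below the rank known for random components. The underlying reason is that a well-isolated rank-one tensor can be found efficiently, whatever else the subspace contains.

Our results do not reach the corresponding threshold for odd orders, such as rank $d^{3/2-\gamma}$ for $d\times d\times d$ tensors. Our noise analysis covers only sums of fourth powers. We also leave open whether the last range of ranks, between $d^{k-o(1)}$ and $d^k/\mathrm{polylog}(d)$, can be handled in polynomial time.

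## References

[AGJ15] A. Anandkumar, R. Ge, M. Janzamin. Learning overcomplete latent variable models through tensor methods. COLT 2015. See also arXiv:1402.5180.

[AHR26] P. Anderson, S. B. Hopkins, A. Rajaraman. A simple algorithm for best separable state. arXiv:2608.10147, 2026.

[AS88] W. Auzinger, H. J. Stetter. An elimination algorithm for the computation of all zeros of a system of multivariate polynomial equations. In *Numerical Mathematics, Singapore*, 1988.

[BCPV19] A. Bhaskara, A. Chen, A. Perreault, A. Vijayaraghavan. Smoothed analysis in unsupervised learning via decoupling. FOCS 2019.

[BFS99] J. F. Buss, G. S. Frandsen, J. O. Shallit. The computational complexity of some problems of linear algebra. *J. Comput. Syst. Sci.*, 1999.

[BKS15] B. Barak, J. A. Kelner, D. Steurer. Dictionary learning and tensor decomposition via the sum-of-squares method. STOC 2015.

[BKS17] B. Barak, P. K. Kothari, D. Steurer. Quantum entanglement, sum of squares, and the log rank conjecture. STOC 2017.

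[CT73] J. M. Combes, L. Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators. *Comm. Math. Phys.*, 1973.

[DCC07] L. De Lathauwer, J. Castaing, J.-F. Cardoso. Fourth-order cumulant-based blind identification of underdetermined mixtures. *IEEE Trans. Signal Process.*, 2007.

[DD17] I. Domanov, L. De Lathauwer. Canonical polyadic decomposition of third-order tensors: relaxed uniqueness conditions and algebraic algorithm. *Linear Algebra Appl.*, 2017.

[DK70] C. Davis, W. M. Kahan. The rotation of eigenvectors by a perturbation. III. *SIAM J. Numer. Anal.*, 1970.

[DL06] L. De Lathauwer. A link between the canonical decomposition in multilinear algebra and simultaneous matrix diagonalization. *SIAM J. Matrix Anal. Appl.*, 2006.

[FGH+10] E. Farhi, D. Gosset, A. Hassidim, A. Lutomirski, D. Nagaj, P. Shor. Quantum state restoration and single-copy tomography for ground states of Hamiltonians. *Phys. Rev. Lett.*, 2010.

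[GL89] O. Goldreich, L. A. Levin. A hard-core predicate for all one-way functions. STOC 1989.

[GNW21] D. Gross, S. Nezami, M. Walter. Schur–Weyl duality for the Clifford group with applications. *Comm. Math. Phys.*, 2021.

[Hås90] J. Håstad. Tensor rank is NP-complete. *J. Algorithms*, 1990.

[HSS19] S. B. Hopkins, T. Schramm, J. Shi. A robust spectral algorithm for overcomplete tensor decomposition. COLT 2019.

[JLV22] N. Johnston, B. Lovitz, A. Vijayaraghavan. Complete hierarchy of linear systems for certifying quantum entanglement of subspaces. *Phys. Rev. A*, 2022.

[JLV23] N. Johnston, B. Lovitz, A. Vijayaraghavan. Computing linear sections of varieties: quantum entanglement, tensor decompositions and beyond. FOCS 2023.

[KKP21] J. Kileel, T. Klock, J. M. Pereira. Landscape analysis of an improved power method for tensor decomposition. NeurIPS 2021.

[KM93] E. Kushilevitz, Y. Mansour. Learning decision trees using the Fourier spectrum. *SIAM J. Comput.*, 1993.

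[KP19] J. Kileel, J. M. Pereira. Subspace power method for symmetric tensor decomposition. arXiv:1912.04007, 2019.

[LRA93] S. E. Leurgans, R. T. Ross, R. B. Abel. A decomposition for three-way arrays. *SIAM J. Matrix Anal. Appl.*, 1993.

[MSS16] T. Ma, J. Shi, D. Steurer. Polynomial-time tensor decompositions with sum-of-squares. FOCS 2016.

[TD26] Tensor decomposition beyond the spectral threshold. arXiv:2612.07768, 2026.

[Wei23] A. S. Wein. Average-case complexity of tensor decomposition for low-degree polynomials. STOC 2023.
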